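\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\B}{\mathbf{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[The sharp threshold for rough sound waves]{The sharp regularity threshold for rough sound waves in $3D$ compressible Euler flow with vorticity and entropy}
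\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $3D$ compressible Euler equations with density and velocity in $H^s$ and with vorticity and entropy gradient in $H^\sigma$. For $3/2<\sigma\le2$, we prove local well-posedness when $s>\frac32+\frac{2}{2+\sigma}$. The equation of state is arbitrary, and no H\"older norm of the data is used. The threshold is sharp: for a genuinely nonlinear gas and $2<s<\frac32+\frac2{2+\sigma}$, there are arbitrarily small isentropic data that launch no $H^s$ solution. In particular, Q.~Wang's conjecture that $\sigma=s-1/2$ suffices is true for $s>\sqrt{17}/2$ and false for $2<s<\sqrt{17}/2$. The proofs rest on: \textbf{i)} a bilinear estimate for sound waves crossing transported quantities; \textbf{ii)} a short proof of Strichartz estimates based on a positive parametrix; and \textbf{iii)} a thin jet of fluid that traps a sound pulse and produces an unbounded blue shift.
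\end{abstract}
\maketitle

\section{Introduction and overview of the main results}

The subject of this paper is the compressible Euler system on $\R^{1+3}$,
\begin{equation}\label{euler}
\B\varrho=-\varrho\dv v,\qquad \B v=-\varrho^{-1}\nabla p,\qquad \B S=0,\qquad \B:=\partial_t+v\cdot\nabla .
\end{equation}
The unknowns are the density $\varrho>0$, the velocity $v$ and the entropy $S$. The pressure $p=p(\varrho,S)$ is any smooth function with $c^2:=\partial_\varrho p>0$. We fix a background density $\bar\varrho>0$.

Disconzi, Luo, Mazzone and Speck \cite{DLMS} controlled the time of classical existence by the $H^s$ norm of $(\varrho-\bar\varrho,v,\curl v,\nabla S)$, for any $s>2$, together with a H\"older norm of certain combinations of $\curl\curl v$ and $\Delta S$ with lower-order terms. We ask how rough the vorticity and entropy can be. The answer involves the exponent
\begin{equation}\label{sstar}
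s_*(\sigma):=\max\Big\{2,\ \frac32+\frac{2}{2+\sigma}\Big\}.
\end{equation}

\begin{theorem}[The sharp threshold (heuristic version)]
If the vorticity and entropy gradient lie in $H^\sigma$, with $\sigma>3/2$, then the sound waves need $s_*(\sigma)$ derivatives in $L^2$. More is enough, and less is not.
\end{theorem}

Three features deserve mention.
\begin{itemize}
\item With $\sigma=s$ we obtain the existence time of \cite{DLMS} without the H\"older hypothesis. For every $s>2$ one can even take $\sigma=2$.
\item Every $\sigma>3/2$ is allowed as soon as $s\ge29/14$. The best result we know of in this regime requires $s\ge5/2$.
\item The optimal exponents for irrotational flow ($s>2$) and for incompressible flow ($\sigma>3/2$) \emph{cannot be reached together}.
\end{itemize}

\subsection{The wave-transport formulation}
Set
\[
U:=(p-p(\bar\varrho,0),\,v,\,S),\qquad \Omega:=(\curl v,\nabla S),\qquad \Box:=\B^2-c^2\Delta,\qquad \partial:=(\partial_t,\nabla).
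\]
Since $c>0$, both $\varrho$ and $c$ are smooth functions of $U$. We write $\f$ for a generic smooth function, and $Q$ for a sum of terms $\f(U)\,\partial U\,\partial U$. The system \eqref{euler} is equivalent to the symmetrizable hyperbolic system
\begin{equation}\label{first}
\B p+\varrho c^2\dv v=0,\qquad \B v+\varrho^{-1}\nabla p=0,\qquad \B S=0 .
\end{equation}
Applying $\B$, $\curl$ and $\nabla$ to \eqref{first} gives
\begin{gather}
\Box p=Q,\qquad \B^2v-c^2\nabla\dv v=Q,\qquad \B^2S=0,\label{second}\\
\B\Omega=\f(U)\,\Omega\,\nabla U.\label{transport}
\end{gather}
For the last equation, note that $\nabla\varrho\times\nabla p=\f(U)\nabla S\times\nabla p$.

\subsection{Statement of the main results}

\begin{theorem}[Control of the time of existence, and well-posedness]\label{main}
Let $3/2<\sigma\le s\le5/2$ and $s>s_*(\sigma)$. Suppose that the initial data satisfy
\begin{equation}\label{data}
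\|(\varrho-\bar\varrho,v)\|_{H^s}+\|\curl v\|_{H^\sigma}+\|S\|_{H^{\sigma+1}}\le D,\qquad \varrho\ge1/D .
\end{equation}
There are $T,C>0$, depending only on $D,s,\sigma,\bar\varrho$ and the equation of state, with the following properties.
\begin{enumerate}
\item If $U(0)\in H^\infty$, then the classical solution exists on $[0,T]$, and
\begin{equation}\label{bounds}
\|U\|_{L^\infty H^s}+\|\Omega\|_{L^\infty H^\sigma}+\|\partial U\|_{L^2L^\infty}\le C .
\end{equation}
\item For general data there is a unique solution on $[0,T]$ satisfying \eqref{bounds}. The pair $(U,\Omega)$ lies in $C([0,T];H^s\times H^\sigma)$ and depends continuously on the data.
\end{enumerate}
\end{theorem}

\begin{theorem}[Ill-posedness below the threshold]\label{ill}
Assume that $\partial_\varrho(\varrho c)\ne0$ at $(\bar\varrho,0)$. Let $3/2\le\sigma<2$ and $2<s<s_*(\sigma)$. For every $\eps>0$ there are data with $S=0$, with $(\varrho-\bar\varrho,v)$ compactly supported and smooth away from one point, and with
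\[
\|(\varrho-\bar\varrho,v)\|_{H^s}+\|\curl v\|_{H^\sigma}\le\eps,
\]
such that for no $T>0$ does \eqref{euler} have a solution with $(\varrho-\bar\varrho,v,S)\in L^\infty([0,T];H^s)$ and $\inf\varrho>0$.
\end{theorem}

The hypothesis on $\varrho c$ is genuine nonlinearity. It holds for every polytropic gas. Wang \cite{W22} conjectured that the isentropic equations are well-posed for $s>2$ and $\sigma=s-1/2$. On this line, the condition $s>s_*(\sigma)$ reads $s^2>17/4$.

\begin{corollary}[Wang's conjecture]
The conjecture holds for $\sqrt{17}/2<s\le5/2$, even with variable entropy. For a genuinely nonlinear gas it fails for $2<s<\sqrt{17}/2=2.0615\ldots$
\end{corollary}

\begin{remark}[What is not proved]
We do not decide the borderline case $s=s_*(\sigma)$ with $\sigma<2$. Theorem \ref{ill} rests on norm inflation for smooth data (Proposition \ref{inflation}). We do not claim that those data form shocks.
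\end{remark}

\subsection{Connections with prior work}
The classical theory \cite{Ma} requires $s>5/2$. For quasilinear wave equations, and thus for irrotational isentropic flow, the works \cite{BC,Ta,KR03} lowered this exponent. Smith and Tataru \cite{ST05} reached $s>2$, with a second proof by Wang \cite{W17}, and Lindblad \cite{Li} showed that this is optimal. Incompressible flow is ill-posed for vorticity in $H^{3/2}$ \cite{BL}.

Independently of \cite{DLMS}, Wang \cite{W22} treated isentropic flow with $2<\sigma<s$. The strongest results known to us are those of Andersson and Zhang \cite{AZ}. For polytropic gases, they prove well-posedness when $2<\sigma<s$, when $s=5/2$ and $\sigma>3/2$, and, for constant entropy, when $s>2$ and $\sigma=2$. They expected $s>2$ and $\sigma>3/2$ to suffice in general.

We use no Strichartz estimate from these papers, but we borrow several ideas. The splitting of the velocity into a wave-part and a vortical part comes from \cite{W22}. Truncating the metric and subdividing time goes back to \cite{BC,Ta}. The renormalization of Raychaudhuri's equation is from \cite{KR03}, and H\"older norms on the spheres of a sound cone appear in \cite{DLMS}. Our parametrix is of Kirchhoff--Sobolev type, as in \cite{KR07}, and our local energy estimate is a Morawetz estimate, as in \cite{MS}.

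The loss $s_*(\sigma)-2$ equals the loss in Tataru's \emph{linear} estimates for $C^\sigma$ metrics \cite{Ta}. Waveguide counterexamples to linear estimates are due to Smith--Sogge \cite{SS} and Smith--Tataru \cite{ST02}. The conversion of a blue shift into energy growth by Gaussian beams follows Ralston \cite{Ra} and Sbierski \cite{Sb}.

\subsection{Paper outline}
\begin{itemize}
\item Section \ref{S:model} explains the exponent, and Section \ref{S:boot} fixes the bootstrap assumptions.
\item Section \ref{S:energy} contains the energy estimates and the bilinear estimate.
\item Section \ref{S:str} proves Theorem \ref{main}, conditionally on the linear Theorem \ref{linear}.
\item Section \ref{S:geom} controls the sound cones, and Section \ref{S:par} proves Theorem \ref{linear}.
\item Section \ref{S:ill}, which is independent of Sections \ref{S:boot}--\ref{S:par}, proves Theorem \ref{ill}.
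\end{itemize}

\section{A model problem}\label{S:model}
This section is heuristic and is not used later. Take $\sigma<2$ and $x'=(x_2,x_3)$. Consider a jet $v=(V(x'),0,0)$ of width $\mu^{-1}$, normalized in $H^{\sigma+1}$, so that $|V|\approx\mu^{-\sigma}$. Sound rays along the jet obey $\ddot x'=-\nabla V$, so they oscillate with frequency $\gamma=\mu^{1-\sigma/2}$. A pulse of frequency $\lambda$ and width $\mu^{-1}$ diffracts in time $\lambda\mu^{-2}$. It is therefore trapped when $\mu^2=\lambda\gamma$, that is, when $\mu=\lambda^{2/(2+\sigma)}$.

A trapped pulse with gradient of size one has $H^s$ norm $\lambda^{s-3/2}\mu^{-1}=\lambda^{s-s_*(\sigma)}$. Thus for $s<s_*(\sigma)$, tiny data can have a nonlinear effect of size one.

To prove Theorem \ref{main}, we show that nothing is worse than this jet. Vorticity can be more concentrated, but only near a few particle paths, and sound crosses these quickly. To prove Theorem \ref{ill}, we must prevent the nonlinear effect from averaging to zero as the pulse oscillates. We do so by modulating the jet in $x_1$.

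\section{Littlewood--Paley projections, bootstrap assumptions, and constants}\label{S:boot}

\subsection{Littlewood--Paley projections}
The symbol of $P_{\le\nu}$ is smooth and radial, equals $1$ for $|\xi|\le\nu$, and vanishes for $|\xi|\ge2\nu$. For dyadic $\nu\ge2$, put $P_\nu=P_{\le\nu}-P_{\le\nu/2}$. We write $M_\nu$ for a generic multiplier with symbol $m(\xi/\nu)$, where $m$ is smooth and supported in $1/4\le|\xi|\le4$. We set $\bar K_\nu(x)=\nu^3(1+\nu|x|)^{-10}$. A function $h\ge0$ is \emph{constant at scale $r$} if $h(y)\lesssim h(y')$ whenever $|y-y'|\le r$.

We use the standard product and composition estimates, and the commutator estimates
\begin{align}
\|[a,M_\nu]\nabla f\|_{L^q}&\lesssim\|\nabla a\|_{L^\infty}\|f\|_{L^q},\qquad q=2,\infty,\label{c1}\\
\|\nu^r[a,M_\nu]\nabla f\|_{\ell^2_\nu L^2}&\lesssim\|\nabla a\|_{L^\infty}\|f\|_{H^r}+\min\big\{\|a\|_{H^r}\|\nabla f\|_{L^\infty},\,\|\nabla a\|_{H^r}\|f\|_{L^\infty}\big\},\label{c2}
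\end{align}
where $r>0$; see \cite[Chapter 2]{BCD}. The first follows from the kernel of $M_\nu$ and an integration by parts. The second follows by splitting $a$ at frequency $\nu/32$.

The \emph{wave-part} and \emph{transport-part} of $P_\nu U$ are
\[
W_\nu=(p_\nu,u_\nu,0):=P_\nu(p,\nabla\Delta^{-1}\dv v,0),\qquad Z_\nu:=P_\nu U-W_\nu=\nu^{-1}M_\nu\Omega .
\]

\subsection{Bootstrap assumptions}
In Sections \ref{S:energy} and \ref{S:str}, $U$ is an $H^\infty$ solution on $[0,T_*]$ whose data satisfy \eqref{data}. Fix a compact subset $\mathfrak K$ of state space, depending only on $D$, whose interior contains the closure of the set of values allowed by \eqref{data}. We assume that
\begin{equation}\label{boot}
U\text{ takes values in }\mathfrak K,\qquad \|\fb\|_{L^2(0,T_*)}\le1,\quad\text{where }\fb(t):=1+\|\partial U(t)\|_{L^\infty}.
\end{equation}
Implicit constants depend only on the quantities listed in Theorem \ref{main}, and $T_*$ is small in terms of them. We write $d_\nu$ for any sequence, possibly depending on $t$, with $\|d_\nu\|_{\ell^2}\lesssim1$. The \emph{particle label} $Y(t,x)$ is defined by $\B Y=0$ and $Y(0,x)=x$. By \eqref{boot}, $|\nabla Y-I|\lesssim T_*^{1/2}$.

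\section{Energy estimates and the structure of the transport-part}\label{S:energy}

\begin{proposition}[Energy and bilinear estimates]\label{energy}
Under \eqref{boot}, the following hold.
\begin{enumerate}
\item[(a)] $\|U\|_{H^s}+\|\partial U\|_{H^{s-1}}+\|\partial^2U\|_{L^2}+\|\Omega\|_{H^\sigma}\lesssim1$.
\item[(b)] $\|\Box W_\nu\|_{L^2}\lesssim\fb\,\nu^{1-s}$ and $\|\Box W_\nu\|_{L^\infty}+\|\B^2Z_\nu\|_{L^\infty}\lesssim\fb^2$.
\item[(c)] There are time-independent functions $h_\nu$, constant at scale $\nu^{-1}$, such that
\[
\|h_\nu\|_{L^2}\lesssim\nu^{-\sigma-1},\qquad |Z_\nu|+\nu^{-2}|\nabla^2Z_\nu|\lesssim h_\nu(Y)+\nu^{-2}\fb .
\]
\item[(d)] If $h$ is constant at scale $r$, where $\lambda^{-1}\le r\le1$, then
\[
\big\|h(Y)\,(\lambda W_\lambda,\ \partial W_\lambda,\ \lambda^{-1}\nabla\partial W_\lambda)\big\|_{L^2L^2}\lesssim r^{-1}\|h\|_{L^2}\,\lambda^{1-s}.
\]
\end{enumerate}
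\end{proposition}

\subsection{The wave-part}
Apply $P_\nu$ to \eqref{first} and use \eqref{c2} with $r=s$. The $L^2$ estimate for symmetrizable systems and Gr\"onwall's inequality give $\|U\|_{H^s}\lesssim1$. The bounds for $\partial U$ and $\partial^2U$ in (a) then follow from the equations. Integrating \eqref{transport} along particle paths gives $\|\Omega\|_{L^\infty}\lesssim1$.

Applying the multiplier that defines $W_\nu$ to \eqref{first}, and using \eqref{c2} again, we find
\begin{equation}\label{firstnu}
\|\B p_\nu+\varrho c^2\dv u_\nu\|_{L^2}+\|\B u_\nu+\varrho^{-1}\nabla p_\nu\|_{L^2}\lesssim\fb\,d_\nu\nu^{-s}.
\end{equation}

The equations \eqref{second} have the form $\partial_t^2U+\f(U)\nabla\partial U=Q$, where $\|Q\|_{L^\infty}\lesssim\fb^2$ and $\|Q\|_{H^{s-1}}\lesssim\fb$. The operator $\nabla\dv$ acts as $\Delta$ on $u_\nu$ and annihilates the velocity component of $Z_\nu$. So (b) follows from \eqref{c1} and \eqref{c2}, with $f=\partial U$ and $r=s-1$. The same proofs give \eqref{firstnu} and (b) with $W_\nu$ replaced by $M_\nu W_\nu$, for any scalar $M_\nu$.

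\subsection{The transport-part}
The right side of \eqref{transport} is only in $H^{s-1}$. We remove its rough part by a normal form, using the fact that the wave-part is almost a material derivative. Apply \eqref{firstnu} to $\partial_j\Delta^{-1}W_\kappa$, and use $\nabla\Delta^{-1}\dv u_\kappa=u_\kappa$. This gives
\begin{gather}
W_\kappa=\B\Theta_\kappa+E_\kappa,\qquad \Theta_\kappa:=-\big(\varrho\,\Delta^{-1}\dv u_\kappa,\ (\varrho c^2)^{-1}\nabla\Delta^{-1}p_\kappa,\ 0\big),\label{nf}\\
\|\Theta_\kappa\|_{L^2}\lesssim d_\kappa\kappa^{-s-1},\qquad\|\Theta_\kappa\|_{L^\infty}\lesssim\fb\kappa^{-2},\qquad\|E_\kappa\|_{L^2}\lesssim\fb\,d_\kappa\kappa^{-s-1}.\notag
\end{gather}
The function $\kappa^{-1}\nabla W_\kappa$ has a representation with the same bounds.

Write $U=U_<+U_>$, where $U_>$ is the sum of the $P_\kappa U$ with $\kappa\ge\nu/32$. Let $a$ denote any function of the form $\f(U)\Omega$. Then $|a|\lesssim1$, $|\B a|\lesssim\fb$ and $\|a\|_{H^\sigma}\lesssim\|\Omega\|_{H^\sigma}$. By \eqref{transport},
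\begin{align*}
\B M_\nu\Omega={}&M_\nu(a\nabla U_<)+[v_<\cdot\nabla,M_\nu]\Omega+v_>\cdot\nabla M_\nu\Omega\\
&+M_\nu(a\nabla U_>)-M_\nu\partial_j(v^j_>\Omega)+M_\nu(\Omega\dv v_>).
\end{align*}
The first line involves only frequencies $\approx\nu$ of $a$ and $\Omega$. By \eqref{c1} and the bound $\|v_>\|_{L^\infty}\lesssim\fb/\nu$, its $L^2$ norm is $\lesssim\fb\,d_\nu\nu^{-\sigma}\|\Omega\|_{H^\sigma}$.

The second line is a sum over $\kappa\gtrsim\nu$ of terms $M_\nu(a\nabla P_\kappa U)$ and $\nu M_\nu(aP_\kappa U)$. The contributions of $Z_\kappa$ are $\lesssim\|M_\kappa\Omega\|_{L^2}$, so their sum obeys the same bound as the first line. For the contributions of $W_\kappa$, we insert \eqref{nf} and use
\[
M_\nu(a\,\B\Theta_\kappa)=\B M_\nu(a\Theta_\kappa)-[\B,M_\nu](a\Theta_\kappa)-M_\nu(\Theta_\kappa\B a).
\]
By \eqref{c1}, the last two terms are $\lesssim\fb\|\Theta_\kappa\|_{L^2}$ in $L^2$. Summing in $\kappa$ and using $\sigma\le s$, we obtain functions $\Gamma_\nu$ with
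\begin{equation}\label{nf2}
\begin{gathered}
\|\B(M_\nu\Omega-\Gamma_\nu)\|_{L^2}\lesssim\fb\,d_\nu\nu^{-\sigma}(1+\|\Omega\|_{H^\sigma}),\\
\|\Gamma_\nu\|_{L^2}\lesssim d_\nu\nu^{-s},\qquad\|\Gamma_\nu\|_{L^\infty}\lesssim\fb\,\nu^{-1}.
\end{gathered}
\end{equation}
Take $M_\nu=P_\nu$, integrate along particle paths, and sum in $\ell^2$. The part $P_{\le1}\Omega$ is controlled by $\|U\|_{H^s}$. We get $\|\Omega(t)\|_{H^\sigma}\lesssim1+\int_0^t\fb\,\|\Omega\|_{H^\sigma}$, and Gr\"onwall's inequality completes the proof of (a).

Now choose $M_\nu$ so that $Z_\nu=\nu^{-1}M_\nu\Omega$. Let $z_\nu(y)$ be the supremum of $\nu^{-1}|M_\nu\Omega-\Gamma_\nu|$ along the particle path with label $y$. By \eqref{nf2} and Minkowski's inequality, $\|z_\nu\|_{L^2}\lesssim\nu^{-\sigma-1}$. Moreover $|Z_\nu|\lesssim z_\nu(Y)+\nu^{-2}\fb$. Frequency localization gives $|\nabla^kZ_\nu|\lesssim\nu^k\bar K_\nu*|Z_\nu|$, and $Y(t,\cdot)$ is bi-Lipschitz. So (c) holds with $h_\nu:=\bar K_\nu*z_\nu$.

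\subsection{Local energy decay near a particle path}

\begin{lemma}[Morawetz estimate]\label{mor}
For every particle path $x_0(t)$, every $r>0$ and every $\phi$,
\[
\frac1r\int_0^{T_*}\!\!\int_{|x-x_0(t)|\le r}|\nabla\phi|^2\,dx\,dt\lesssim\|\partial\phi\|_{L^\infty L^2}^2+\|\Box\phi\|_{L^1L^2}^2 .
\]
\end{lemma}

\begin{proof}
Let $w=(r^2+|x-x_0(t)|^2)^{1/2}$ and $A\phi=\nabla w\cdot\nabla\phi+\frac12(\Delta w)\phi$. The operator $A$ is skew-adjoint. Since $\dot x_0=v(t,x_0)$, we have $|\B\nabla^kw|\lesssim\fb\,w^{1-k}$. Hardy's inequality gives $\|A\phi\|_{L^2}\lesssim\|\nabla\phi\|_{L^2}$ and $\|[\B,A]\phi\|_{L^2}\lesssim\fb\|\nabla\phi\|_{L^2}$. Integrating by parts,
\[
\frac d{dt}\int\B\phi\,A\phi=\int\Box\phi\,A\phi-\int c^2\Big(\nabla^2w(\nabla\phi,\nabla\phi)-\frac14(\Delta^2w)\phi^2\Big)+O\big(\fb\|\partial\phi\|_{L^2}^2\big).
\]
Now use $\nabla^2w\ge r^2w^{-3}I$ and $\Delta^2w=-15r^4w^{-7}\le0$, and integrate in time.
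\end{proof}

To prove (d), note that for $k=0,1,2$, each component of $\nabla^kW_\lambda$ is a sum of derivatives $\partial_j\phi$ with $\phi=\lambda^{k-1}M_\lambda W_\lambda$. By (a), (b) and Lemma \ref{mor}, the integral of $|\nabla^kW_\lambda|^2$ over a tube $\{|Y-y|\le r\}$ is $\lesssim r\lambda^{2k-2s}$. Cover the label space by balls of radius $r$ with centers $y_j$ and bounded overlap. Since $\sum_jh(y_j)^2\lesssim r^{-3}\|h\|_{L^2}^2$, this proves (d) for spatial derivatives.

By \eqref{firstnu}, a time derivative of $W_\lambda$ or $\nabla W_\lambda$ can be replaced by spatial derivatives. The remainders contribute $\lesssim\|h\|_{L^\infty}\lambda^{-s}\lesssim r^{-3/2}\|h\|_{L^2}\lambda^{-s}$, which is acceptable. This completes the proof of Proposition \ref{energy}. \qed

\section{Strichartz estimates for the wave-part, and the proof of Theorem \ref{main}}\label{S:str}

\begin{theorem}[Strichartz estimate with the sharp loss]\label{str}
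Under \eqref{boot}, for every small $\eps>0$,
\[
\|\nabla W_\lambda\|_{L^2([0,T_*];L^\infty)}\lesssim_\eps\lambda^{s_*(\sigma)-s+\eps}.
\]
\end{theorem}

\subsection{Proof of Theorem \ref{main} given Theorem \ref{str}}
Bernstein's inequality gives $\|\nabla W_\lambda\|_{L^2L^\infty}\lesssim T_*^{1/2}\lambda^{1/2}$ and $\|\nabla Z_\lambda\|_{L^\infty}\lesssim\lambda^{3/2-\sigma}$. Combining these with Theorem \ref{str} and summing in $\lambda$, we get $\|\fb\|_{L^2}\lesssim T_*^\delta$ for some $\delta>0$. Also $|U(t)-U(0)|\le T_*^{1/2}$. For small $T_*$ this improves \eqref{boot}. A classical solution continues as long as it stays in $\mathfrak K$ and $\int\fb\,dt$ is finite \cite{Ma}. This proves part (1).

Two solutions that satisfy \eqref{bounds} obey the usual $L^2$ difference estimate, which gives uniqueness. It also shows that the solutions with mollified data converge, which gives existence.

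For continuity we use the standard device of slowly varying weights. The proof of Proposition \ref{energy}(a) is unchanged if $\nu^s$ and $\nu^\sigma$ are multiplied by a nondecreasing weight $w(\nu)$ with $w(2\nu)\le2^{1/10}w(\nu)$. A convergent sequence of data is bounded in the weighted norms for some such $w$ tending to infinity. Hence the high-frequency tails of the solutions are small, uniformly in time and along the sequence. Continuity in $L^2$, both in time and in the data, therefore implies continuity in $H^s\times H^\sigma$. \qed

\subsection{The linear Strichartz estimate}
In this subsection, $g=(v,c)$ is any pair of smooth functions with bounded derivatives on $[0,\ell]\times\R^3$, where $\ell\le1$. It need not come from a solution. The operators $\B$ and $\Box$ are formed from $g$, and $\Box g$ is computed componentwise.

\begin{definition}[Approximate cones]
An \emph{$\eta$-cone} with vertex $(t_0,x_0)$ is a continuous map $X:[0,r_0]\times\Sp\to\R^3$, smooth for $r>0$, such that $t_0+r_0\le\ell$, $X(0,\cdot)=x_0$, and
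\[
|\partial_rX-v(t_0+r,X)-c_0\omega|+|r^{-1}d_\omega X-c_0\,d\omega|\le\eta,\qquad c_0:=c(t_0,x_0).
\]
Its sections are $\cS_t:=X(t-t_0,\Sp)$.
\end{definition}

\begin{theorem}[Linear Strichartz estimate]\label{linear}
Fix $\eps,C_0>0$. Let $\Lambda$ be large in terms of them, and put $\eta=\Lambda^{-\eps}$. Let $E\subset[0,\ell]\times\R^3$ be relatively open. Assume that $|v|+c+c^{-1}\le C_0$, that
\begin{equation}\label{H1}
\|\partial g\|_{L^2L^\infty}\le\eta^4,\qquad\|\nabla\partial g\|_{L^\infty}+\|\nabla\Box g\|_{L^\infty}\le\Lambda^{C_0},
\end{equation}
and that every $\eta$-cone with vertex in $E$ satisfies
\begin{equation}\label{H2}
\int\|\Box g\|_{L^\infty(\cS_t)}\,dt\le\eta^4 .
\end{equation}
If $\phi$ has spatial frequencies in $\Lambda/16\le|\xi|\le\Lambda$, then
\[
\|\mathbf 1_E\,\phi\|_{L^2L^\infty}\lesssim(\log\Lambda)^{3/2}\Big(\inf_t\|\partial\phi(t)\|_{L^2}+\|\Box\phi\|_{L^1L^2}\Big).
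\]
\end{theorem}

Both sides scale in the same way under dilations of spacetime. So on a time interval of length at most $\tau$, the theorem applies to frequencies $\approx\Lambda/\tau$, with the same conclusion. The smallness conditions become $\tau^{1/2}\|\partial g\|_{L^2L^\infty}\le\eta^4$ and $\tau\int\|\Box g\|_{L^\infty(\cS_t)}dt\le\eta^4$.

\subsection{Proof of Theorem \ref{str} given Theorem \ref{linear}}
We may assume that $\lambda$ is large. We may also replace $\sigma$ by $\min\{\sigma,2\}$. Set
\[
\beta=\frac{2-\sigma}{2+\sigma}\in\Big[0,\frac17\Big),\qquad\mu=\lambda^{(1+\beta)/2},\qquad\tau_0=\lambda^{-\beta-\eps}.
\]
Then $s_*(\sigma)=2+\beta/2$, $\mu^2\ge\lambda$, $\lambda\mu^{-\sigma}=\lambda^\beta$ and $\mu^{2-\sigma}=\lambda^{2\beta}$.

\subsubsection*{Step 1: the truncated metric}
Define
\[
\tilde U:=P_{\le\lambda}U-\sum_{\mu<\nu\le\lambda}Z_\nu,\qquad\tilde g:=(\tilde v,c(\tilde U)),\qquad h_>:=\sum_{\mu<\nu\le\lambda}h_\nu,
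\]
and let $\tilde\Box$ be the operator formed from $\tilde g$. Bernstein's inequality gives $|U-\tilde U|\lesssim\mu^{-1/2}$. By Proposition \ref{energy}(c),
\[
|U-\tilde U|\lesssim\lambda^{-1}\fb+h_>(Y),\qquad|\partial\tilde U|\lesssim\fb\log\lambda,\qquad|\nabla\partial\tilde U|\lesssim\lambda\fb .
\]
For any function $\phi$ we have
\[
|(\tilde\Box-\Box)\phi|\lesssim|U-\tilde U|\,|\nabla\partial\phi|+\fb\log\lambda\,|\nabla\phi| .
\]
Take $\phi=W_\lambda$, and apply parts (b) and (d) of Proposition \ref{energy}, the latter to each $h_\nu$. This gives
\begin{equation}\label{source}
\|\tilde\Box W_\lambda\|_{L^2L^2}\lesssim\lambda^{1-s}\Big(\log\lambda+\lambda\sum_{\nu>\mu}\nu^{-\sigma}\Big)\lesssim\lambda^{1-s+\beta}\log\lambda .
\end{equation}
Take instead $\phi=\tilde U$, and use (b), (c) and $\Box Z_\nu=\B^2Z_\nu-c^2\Delta Z_\nu$. With the chain rule, this gives
\begin{equation}\label{boxg}
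|\tilde\Box\tilde g|\lesssim\fb^2\log^2\lambda+\sum_{\nu\le\mu}\nu^2h_\nu(Y)+\lambda\fb\,h_>(Y).
\end{equation}
By (a) and Bernstein's inequality, $\nabla\partial\tilde g$ and $\nabla\tilde\Box\tilde g$ are bounded by a fixed power of $\lambda$.

\subsubsection*{Step 2: restriction to cones}
Let $\lambda^{-1/2}\le\tau\le\tau_0$. Let $X$ be an $\eta$-cone for $\tilde g$, with $\eta$ small and $r_0\le\tau$, whose vertex has label $y_0$. Recall that $\B Y=0$ and that $\nabla Y-I$ and $\tilde v-v$ are small. Hence the map $r\omega\mapsto Y(t_0+r,X(r,\omega))$ has differential close to $c_0I$, and so it is bi-Lipschitz. In particular, points of $\cS_t$ and $\cS_{t'}$ have labels at distance $\gtrsim|t-t'|$.

Let $\nu\ge1/\tau$. In each time interval of length $1/\nu$, choose a point of the cone at which $h_\nu(Y)$ is maximal. The balls of radius $1/\nu$ around the labels of these points have bounded overlap. Since $h_\nu$ is constant at scale $1/\nu$,
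\[
\int\|h_\nu(Y)\|_{L^\infty(\cS_t)}^2\,dt\lesssim\nu^2\int_{B(y_0,C\tau)}h_\nu^2\,dy .
\]
For $\nu<1/\tau$ we simply use $\nu^2h_\nu\lesssim\nu^{5/2-\sigma}\le\nu$. Introduce the measure
\[
d\varpi:=\sum_{\nu\le\mu}\nu^6h_\nu^2\,dy,\qquad\varpi(\R^3)\lesssim\lambda^{4\beta}\log\lambda .
\]
By \eqref{boxg}, \eqref{boot} and the Cauchy--Schwarz inequality,
\begin{equation}\label{cone}
\tau\int\|\tilde\Box\tilde g\|_{L^\infty(\cS_t)}dt\lesssim\tau\log^2\lambda+\big(\tau^3\,\varpi(B(y_0,C\tau))\log\lambda\big)^{1/2}+\tau\lambda\mu^{-\sigma}.
\end{equation}
The first and last terms are at most $\lambda^{-\eps}\log^2\lambda$.

\subsubsection*{Step 3: a stopping time}
Put $C_1=C+1$, with $C$ as in \eqref{cone}. For each label $y$, let $\tau(y)$ be the largest $\tau\in\{2^{-j}\tau_0:j\ge0\}$ such that
\[
\tau^3\,\varpi(B(y,C_1\tau))\le\lambda^{-\eps}.
\]
This inequality holds whenever $\tau\le\lambda^{-4\beta/3-\eps}$. So $\tau(y)\ge\lambda^{-1/2}$, and $\tau(\cdot)$ takes $O(\log\lambda)$ values.

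Fix one such value $\tau$, and let $\{y_j\}$ be a maximal $\tau$-separated subset of $\{y:\tau(y)=\tau\}$. If $\tau<\tau_0$, each ball $B(y_j,2C_1\tau)$ has measure $\gtrsim\lambda^{-\eps}\tau^{-3}$. These balls have bounded overlap, so their number satisfies
\begin{equation}\label{count}
N_\tau\lesssim\tau^3\lambda^{4\beta+\eps}\log\lambda\lesssim\tau_0^{-1}.
\end{equation}
Let $E_\tau=\bigcup_j\{|Y-y_j|<\tau\}$. The sets $E_\tau$ cover $[0,T_*]\times\R^3$.

Divide $[0,T_*]$ into intervals $I$ of length $\tau$, except that the last may be shorter. By Step 1 and \eqref{cone}, the rescaled Theorem \ref{linear} applies on each $I$ to $\tilde g$ and $E_\tau$, with $\Lambda=4\tau\lambda$ and with $\eps/10$ in place of $\eps$.

\subsubsection*{Step 4: summation}
Fix a Schwartz function $\chi\ge0$, with compactly supported Fourier transform, such that $\chi\ge1$ on a large ball. Let $x_j^I$ be the position of the particle $y_j$ at the start of $I$. Put
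\[
\chi_I(x)=\sum_j\chi\Big(\frac{x-x^I_j}\tau\Big),\qquad h(y)=\sum_j\Big(1+\frac{|y-y_j|}\tau\Big)^{-10}.
\]
For $t\in I$, we have $\chi_I\ge1$ on $E_\tau$ and $|\nabla^k\chi_I|\lesssim\tau^{-k}h(Y)\lesssim\tau^{-k}$. The function $\phi=\chi_IW_\lambda$ has the required frequency support, and
\[
|\tilde\Box\phi|\lesssim|\tilde\Box W_\lambda|+\tau^{-1}h(Y)\,|(\lambda W_\lambda,\partial W_\lambda)|+\tau^{-1}\fb\log\lambda\,|W_\lambda| .
\]
Apply Theorem \ref{linear} to $\phi$. Bound $\inf_t\|\partial\phi\|_{L^2}^2$ by its average over $I$, or by $C\lambda^{2-2s}$ on the last interval. Squaring and summing over $I$, we obtain
\[
\|\mathbf 1_{E_\tau}W_\lambda\|_{L^2L^\infty}^2\lesssim\log^3\lambda\,\Big(\lambda^{2-2s}+\tau^{-1}\|h(Y)(\lambda W_\lambda,\partial W_\lambda)\|_{L^2L^2}^2+\tau\|\tilde\Box W_\lambda\|_{L^2L^2}^2\Big).
\]
We claim that the middle term is $\lesssim\tau_0^{-1}\lambda^{2-2s}$. If $\tau=\tau_0$, this follows from $h\lesssim1$. If $\tau<\tau_0$, it follows from Proposition \ref{energy}(d), the bound $\|h\|_{L^2}^2\lesssim N_\tau\tau^3$, and \eqref{count}. By \eqref{source}, the last term is $\lesssim\tau_0\lambda^{2\beta+2-2s}\log^2\lambda$.

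Summing over $\tau$ gives $\|W_\lambda\|_{L^2L^\infty}\lesssim\lambda^{1-s+\beta/2+\eps}$. Theorem \ref{str} follows by Bernstein's inequality. \qed

\section{Estimates for the acoustic geometry}\label{S:geom}
In this section and the next, we assume the hypotheses of Theorem \ref{linear}. Fix a vertex $(t_0,x_0)\in E$ and write $r=t-t_0$. The sound cone is generated by the rays
\begin{equation}\label{rays}
\partial_rX=v+cn,\qquad\partial_rn=-(I-n\otimes n)(\nabla c+n_j\nabla v^j),\qquad(X,n)|_{r=0}=(x_0,\omega).
\end{equation}
The quantity $n\cdot d_\omega X$ solves a linear homogeneous ODE and vanishes at $r=0$. So $n$ is the Euclidean unit normal to $\cS_t=X(r,\Sp)$ as long as $X(r,\cdot)$ is an immersion.

All geometric quantities below are Euclidean. Let $\theta$ be the shape operator of $\cS_t$, viewed as a symmetric $3\times3$ matrix with $dn=\theta\,dX$ and $\theta n=0$. Let $H$ be its trace.

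\begin{proposition}[Control of the sound cones]\label{geom}
There is a function $\fm(t)\ge\|\partial g(t)\|_{L^\infty}$, independent of the vertex, with $\|\fm\|_{L^2}\lesssim\eta^2$ and the following property. The rays \eqref{rays} form an $\eta$-cone up to time $\ell$, and
\begin{equation}\label{Hbound}
|cH-2/r|\lesssim\fm(t),\qquad\operatorname{area}(\cS_t\cap B)\lesssim\min\{r,\rho\}^2
\end{equation}
for every ball $B$ of radius $\rho$.
\end{proposition}

Choose $\alpha>0$ so small that $\eta^{4(1-\alpha)}\Lambda^{C_0\alpha}\le\eta^2$. In this section, $\|\cdot\|$ is the norm of the algebra $C^\alpha(\Sp)$, and functions on $\cS_t$ are pulled back by $X$. Put
\[
a=\frac1{c_0r},\qquad k=\theta-a(I-n\otimes n).
\]

\subsection{An elliptic estimate}

\begin{lemma}\label{ell}
If $\|a\,dX-d\omega\|$ is small enough, then $\|k\|\lesssim\|H-2a\|$.
\end{lemma}

\begin{proof}
For $G:\Sp\to\R^3$, let
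\[
\mathcal D_XG=\sum_{A=1,2}(e_A\cdot\partial_{e_A}G,\ e_A\times\partial_{e_A}G),
\]
where $e_1,e_2$ is an orthonormal frame tangent to $\cS_t$. Let $\mathcal D_0$ be the same operator on the round unit sphere. Its symbol is injective.

If $\mathcal D_0G=0$, then $dG$ is tangential, symmetric and trace-free. Since $d(dG)=0$, it is a Codazzi tensor. By Hopf's theorem, a trace-free Codazzi tensor on $\Sp$ vanishes. So the kernel of $\mathcal D_0$ consists of constants, and Schauder theory gives $\|dG\|\lesssim\|\mathcal D_0G\|$.

The coefficients of $a^{-1}\mathcal D_X-\mathcal D_0$ are small in $C^\alpha$, so $\|dG\|\lesssim a^{-1}\|\mathcal D_XG\|$. Apply this to $G=n-aX$, for which $dG=k\,dX$ and $\mathcal D_XG=(H-2a,0)$.
\end{proof}

\subsection{Raychaudhuri's equation}
We write $O(\cdot)$ for expressions that are linear in the indicated factors, with coefficients smooth in $(g,n)$. Along the cone, $\partial_r=\B+c\,\partial_n$. Put $\underline Lf=\B f-c\,\partial_nf$. Then
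\[
\partial_r(\underline Lf)=\B^2f-c^2\nabla^2f(n,n)+O(\partial g)\nabla f.
\]
We also have
\begin{equation}\label{lap}
\Delta f=\Delta_\cS f+\nabla^2f(n,n)+H\partial_nf .
\end{equation}
Together these give
\[
c^2\Delta_\cS f=-\Box f+\partial_r(\underline Lf)-c^2H\partial_nf+O(\partial g)\nabla f .
\]
Differentiating $H=\dv_\cS n$ with the help of \eqref{rays}, we get
\[
\partial_rH=-c|\theta|^2-\Delta_\cS c-n_j\Delta_\cS v^j-2\theta_{ij}\partial_iv^j .
\]
Let $\Gamma=c^{-2}(\underline Lc+n_j\underline Lv^j)=O(\partial g)$. The last two identities yield
\[
\partial_r(H+\Gamma)=-c|\theta|^2+O(\Box g)+O(\partial g)(\partial g,\theta).
\]
Finally, set $\zeta=H+\Gamma-2a$. Since $|\theta|^2=2a^2+2a\operatorname{tr}k+|k|^2$, $\operatorname{tr}k=\zeta-\Gamma$ and $\partial_ra=-c_0a^2$, we arrive at
\begin{equation}\label{ray}
\partial_r\zeta+\frac2r\zeta=O(\Box g)-c|k|^2+O\Big(\partial g,\frac{c-c_0}r\Big)\Big(\partial g,\,k,\,\frac1r\Big).
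\end{equation}

\subsection{Proof of Proposition \ref{geom}}
Let $\fn(t)=\|\partial g(t)\|_{C^\alpha(\R^3)}$. By \eqref{H1} and interpolation, $\|\fn\|_{L^2}\lesssim\eta^2$. Let $\mathcal M$ be the uncentered Hardy--Littlewood maximal operator in $t$, and set $\fm=\eta^2+\mathcal M\mathcal M\fn$. Then $\|\fm\|_{L^2(0,\ell)}\lesssim\eta^2$.

The map $(X-x_0)/r$ is smooth up to $r=0$, so $k$ and $\zeta$ are bounded near the vertex. We may thus make the bootstrap assumptions
\[
\|r^{-1}dX-c_0\,d\omega\|\le\eta/2,\qquad\int_0^r\|k\|^2\le\eta^2 .
\]
They imply $\|\partial g\|\lesssim\fn$ on the cone. Integrating along the rays gives $\|n-\omega\|+\|c-c_0\|\lesssim\eta^2$ and $\|c-c_0\|\lesssim r\,\mathcal M\fn$. Hence $X$ is an $\eta$-cone. By \eqref{H2}, \eqref{H1} and interpolation on $\Sp$, we have $\int\|\Box g\|\,dr\lesssim\eta^2$.

Multiply \eqref{ray} by $r^2$ and integrate from the vertex. This gives
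\[
\|\zeta(r)\|\lesssim\frac1r\int_0^r\mathcal M\fn+\int_0^r\big(\|\Box g\|+(\mathcal M\fn)^2+\|k\|^2\big)\lesssim\fm(t).
\]
By Lemma \ref{ell}, $\|k\|\lesssim\fm$, and so $\int\|k\|^2\lesssim\eta^4$. Next, \eqref{rays} gives
\[
\partial_r(r^{-1}dX)=\Big(\nabla v+n\otimes\nabla c+ck+a(c-c_0)I\Big)\,r^{-1}dX .
\]
The matrix in parentheses has norm $\lesssim\fm$, so $\|r^{-1}dX-c_0\,d\omega\|\lesssim\eta^2$. Both bootstrap assumptions have been improved.

The first bound in \eqref{Hbound} follows from $cH-2/r=c\operatorname{tr}k+2a(c-c_0)$. The second holds because $X/(c_0r)$ is $C^1$-close to a translate of the round embedding. \qed

\section{A positive parametrix, and the proof of Theorem \ref{linear}}\label{S:par}
We use an approximate fundamental solution that is a positive measure. Its errors are dominated pointwise by the measure itself, so they can be absorbed without any orthogonality argument.

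\subsection{The parametrix}
For a vertex $(t_0,x_0)\in E$ and $t>t_0$, define distributions on $\R^3$ by
\[
\langle\Psi_0,\varphi\rangle=\frac1r\int_{\cS_t}\varphi\,dA,\qquad\langle\Pi_0,\varphi\rangle=\frac1r\int_{\cS_t}\Big(c\,\partial_n\varphi+\frac\varphi r\Big)dA .
\]
As $t\downarrow t_0$, we have $\Psi_0\to0$ and $\Pi_0\to4\pi c_0^2\delta_{x_0}$. In the rest of this section, $O(\cdot)$ denotes a size bound. For time-independent $\varphi$, we claim that
\begin{equation}\label{par}
\begin{aligned}
\tfrac d{dt}\langle\Psi_0,\varphi\rangle&=\langle\Psi_0,v\cdot\nabla\varphi\rangle+\langle\Pi_0,\varphi\rangle+\langle\Psi_0,O(\fm)\varphi\rangle,\\
\tfrac d{dt}\langle\Pi_0,\varphi\rangle&=\langle\Pi_0,v\cdot\nabla\varphi\rangle+\langle\Psi_0,c^2\Delta\varphi\rangle+\langle\Psi_0,O(\fm)(\nabla\varphi,\varphi/r)\rangle .
\end{aligned}
\end{equation}
Indeed, by \eqref{Hbound},
\[
\partial_r(dA/r)=(cH+\dv_\cS v-1/r)\,dA/r=(1/r+O(\fm))\,dA/r .
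\]
This proves the first identity. For the second, let $G=c\,\partial_n\varphi+\varphi/r$. Then
\[
\partial_rG+\frac Gr=\Big(c\,\partial_n+\frac1r\Big)(v\cdot\nabla\varphi)+c^2\nabla^2\varphi(n,n)+\frac{2c}r\partial_n\varphi+O(\fm)\nabla\varphi .
\]
By \eqref{lap} and \eqref{Hbound}, the two middle terms equal $c^2\Delta\varphi-c^2\Delta_\cS\varphi+O(\fm)\nabla\varphi$. Integrating $c^2\Delta_\cS\varphi$ by parts on $\cS_t$ produces another term $O(\fm)\nabla\varphi$. This proves \eqref{par}.

\subsection{Superposition}
Let $f\ge0$ satisfy $\|f\|_{L^2(0,\ell)}\le1$. Let $x(\cdot)$ be measurable, with $(t_0,x(t_0))\in E$ whenever $f(t_0)\ne0$. Using the vertices $(t_0,x(t_0))$, define
\[
(\Psi,\Pi,\Psi')(t)=\int_0^tf(t_0)\,(\Psi_0,\Pi_0,r^{-1}\Psi_0)\,dt_0,\qquad N=1+\sup_t\|\bar K_\Lambda*\Psi(t)\|_{L^2}.
\]
The measures $\Psi$ and $\Psi'$ are positive and have bounded mass. In particular, $N$ is finite.

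\begin{proposition}[The $L^2$ bound for the parametrix]\label{N}
$N\lesssim(\log\Lambda)^{3/2}$.
\end{proposition}

\begin{proof}
Let $1\le\kappa\le\Lambda$. Since $\bar K_\kappa\lesssim\bar K_\kappa*\bar K_\Lambda$, we have $\|\bar K_\kappa*\Psi\|_{L^2}\lesssim N$. We also have $\|\bar K_\kappa*\Psi'\|_{L^2}\lesssim\kappa N$. To see this, note that the part of $\Psi'$ with $r\ge1/\kappa$ is at most $\kappa\Psi$, while the rest has mass $\lesssim\int_{t-1/\kappa}^tf\le\kappa^{-1/2}$.

Let $K_\kappa$ be the kernel of $P_{\le\kappa}$, and set $\psi=K_\kappa*\Psi$ and $\xi=K_\kappa*\Pi$. Apply \eqref{par} with $\varphi(y)=K_\kappa(x-y)$, and replace $v(y)$ and $c(y)$ in the main terms by $v(x)$ and $c(x)$. Since $|g(x)-g(y)|\le\fm|x-y|$, we obtain
\begin{equation}\label{moll}
\B\psi=\xi+e_0,\qquad\B\xi=c^2\Delta\psi+F+e_1,
\end{equation}
where $F=4\pi c^2(t,x(t))\,f(t)\,K_\kappa(x-x(t))$ and
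\[
|e_0|+\kappa^{-1}|\nabla e_0|\lesssim\fm\,\bar K_\kappa*\Psi,\qquad|\xi|+\fm^{-1}|e_1|\lesssim\bar K_\kappa*(\kappa\Psi+\Psi').
\]
Therefore
\begin{equation}\label{errs}
\kappa\|\psi\|_{L^2}+\|\nabla\psi\|_{L^2}+\|\xi\|_{L^2}\lesssim\kappa N,\qquad\kappa\|e_0\|_{L^2}+\|\nabla e_0\|_{L^2}+\|e_1\|_{L^2}\lesssim\fm\,\kappa N .
\end{equation}

The area bound in \eqref{Hbound} gives $\bar K_\kappa*\Psi_0\lesssim r^{-1}\kappa^3\min\{r,\kappa^{-1}\}^2$. This yields the dispersive estimate
\[
\|\xi(t)\|_{L^\infty}\lesssim\kappa^2\int_0^t\frac{f(t_0)\,dt_0}{t-t_0+\kappa^{-1}},\qquad\text{so that}\qquad\|\xi\|_{L^2L^\infty}\lesssim\kappa^2\log\Lambda .
\]
Since $\|F\|_{L^2L^1}\lesssim1$, we get $\iint|F\xi|\lesssim\kappa^2\log\Lambda$.

The energy $\mathcal E=\int(\xi^2+c^2|\nabla\psi|^2)\,dx$ vanishes at $t=0$. By \eqref{moll} and \eqref{errs},
\[
\mathcal E'\lesssim\fm\,\mathcal E+\int|F\xi|\,dx+\fm\,\kappa N\mathcal E^{1/2}.
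\]
Hence $\kappa^{-1}\|\nabla\psi\|_{L^\infty L^2}\lesssim(\log\Lambda)^{1/2}+\eta^2N$.

This bounds the $L^2$ norm of $\hat\Psi(t)$ on the annulus of frequencies between $\kappa/2$ and $\kappa$. On the unit ball, $|\hat\Psi|\lesssim1$. Summing over $O(\log\Lambda)$ annuli,
\[
\|\hat\Psi(t)\|_{L^2(B(0,\Lambda))}\lesssim(\log\Lambda)^{3/2}+\eta^2N\log\Lambda .
\]
Choose a Schwartz function $K^+\ge0$ of integral one, with Fourier transform supported in the unit ball, and let $K^+_\Lambda=\Lambda^3K^+(\Lambda\,\cdot)$. Then $\bar K_\Lambda\lesssim\bar K_\Lambda*K^+_\Lambda$. Because $\Psi\ge0$, it follows that
\[
\|\bar K_\Lambda*\Psi\|_{L^2}\lesssim\|K_\Lambda^+*\Psi\|_{L^2}\lesssim\|\hat\Psi\|_{L^2(B(0,\Lambda))}.
\]
Thus $N\lesssim(\log\Lambda)^{3/2}+\eta^2N\log\Lambda$, and the last term can be absorbed.
\end{proof}

\subsection{Proof of Theorem \ref{linear}}
We may assume that $\phi$ is real. Take $\kappa=\Lambda$. Since $P_{\le\Lambda}\phi=\phi$, we have $\int F\phi\,dx=4\pi f(t)\,(c^2\phi)(t,x(t))$. By \eqref{moll},
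\begin{align*}
\frac d{dt}\int(\xi\phi-\psi\B\phi)=\int\Big(&F\phi-\psi\Box\phi+e_1\phi-e_0\B\phi\\
&+\nabla c^2\cdot(\psi\nabla\phi-\phi\nabla\psi)+(\xi\phi-\psi\B\phi)\dv v\Big).
\end{align*}
Integrate in time, and use \eqref{errs} and $\Lambda\|\phi\|_{L^2}\lesssim\|\nabla\phi\|_{L^2}$. We get
\[
\Big|\int f(t)\,(c^2\phi)(t,x(t))\,dt\Big|\lesssim N\big(\|\partial\phi\|_{L^\infty L^2}+\|\Box\phi\|_{L^1L^2}\big).
\]
The standard energy estimate bounds $\|\partial\phi\|_{L^\infty L^2}$ by a multiple of $\inf_t\|\partial\phi\|_{L^2}+\|\Box\phi\|_{L^1L^2}$. Now take the supremum over $f$ and $x(\cdot)$, treating the two signs of $\phi$ separately, and apply Proposition \ref{N}. This proves Theorem \ref{linear}, and with it Theorem \ref{main}. \qed

\section{Ill-posedness below the threshold}\label{S:ill}
In this section $S\equiv0$, and the hypotheses of Theorem \ref{ill} are in force. By rescaling time, we may assume that $c(\bar\varrho)=1$. We now write $U=(q,v)$, where $q=\int_{\bar\varrho}^\varrho c\,d\varrho/\varrho$, and we regard $c$ as a function of $q$. The equations become the symmetric system
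\begin{equation}\label{sym}
\partial_tU+A_j(U)\partial_jU:=(\B q+c\dv v,\ \B v+c\nabla q)=0 .
\end{equation}
Genuine nonlinearity says that $\varkappa:=1+c'(0)\ne0$. A \emph{ray} is a trajectory $(x(t),\xi(t))$ of the Hamiltonian $v\cdot\xi+c|\xi|$. We write $B_\eps$ for the ball of radius $\eps$ centered at the origin.

\begin{proposition}[Unbounded blue shift]\label{blue}
Let $\eps>0$, $0<T\le\eps/4$ and $L>1$. There is a smooth solution $U$ on $[0,T]$, invariant under rotations and reflections fixing the $x_1$-axis, with data supported in $B_\eps$, such that
\[
\|U(0)\|_{H^s}+\|\curl v(0)\|_{H^\sigma}+\|U\|_{L^\infty}\le\eps .
\]
Moreover, it has a ray that runs along the axis inside $B_{\eps/2}$, with $|\xi(0)|=1$ and $|\xi(T)|\ge L$.
\end{proposition}

We prove this in Subsections \ref{ss1}--\ref{ss4}. Choose $\beta$ with
\[
2(s-2)<\beta<\frac{2-\sigma}{2+\sigma}\le\frac17 .
\]
Choose $\delta>0$ small in terms of $\beta$ and $s$. Fix a real number $A$ with $\exp(\frac29\varkappa AT)>L$. For a parameter $\lambda\to\infty$, set
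\[
\gamma=\lambda^\beta,\quad\mu=(\lambda\gamma)^{1/2},\quad N=\lambda^\delta,\qquad\tau=\gamma x_1,\quad\Theta=\lambda(x_1-t),\quad y=\mu x'.
\]
Constants may depend on $\eps,T,A$, but not on $\lambda$. We write $\cO(a)$ for a function that, together with each of its $(\tau,\Theta,y)$-derivatives, is $\lesssim_ma\langle\Theta/N\rangle^{-m}\langle y\rangle^{-m}$ for every $m$. For a large fixed integer $M$, we use the norm $\|f\|_M=\sum_{k\le M}\lambda^{-k}\|\nabla^kf\|_{L^2}$. Then
\begin{equation}\label{vol}
\|\cO(a)\|_M\lesssim a\,N^{1/2}\lambda^{-1}\gamma^{-1/2}.
\end{equation}

\subsection{The jet}\label{ss1}
Define $\phi(\tau)$, $R(\tau)$ and $K(\tau)$ by
\[
R=1+\tfrac12\cos3\phi,\qquad\dot\phi=R^{-2},\quad\phi(0)=0,\qquad K=R^{-4}-\ddot R/R,
\]
where dots denote $\tau$-derivatives. The functions $R$, $K$ and $e^{3i\phi}$ are smooth and periodic in $\tau$. Let $\chi$ be a smooth cutoff that equals $1$ on $[0,1/2]$ and is supported in $[0,1)$. Put
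\[
G=\tfrac18\gamma^2K(\tau)|x'|^2\,\chi(|y|/\log\lambda)\,\chi(|x|/\eps),\qquad\bar v=\big(\nabla_{x'}\cdot(x'G),\ -x'\partial_1G\big).
\]
Then $\dv\bar v=0$, and $\bar v$ vanishes on the axis. Where the cutoffs equal $1$, we have $\bar v^1=\frac\gamma{2\lambda}K|y|^2$. Direct estimation gives
\begin{equation}\label{jet}
|\nabla^k\bar v|\lesssim\frac\gamma\lambda\mu^k\log^2\lambda,\qquad|\nabla^k(\bar v\cdot\nabla\bar v)|\lesssim\frac{\gamma^3}{\lambda^2}\mu^k\log^4\lambda .
\end{equation}
The support of $\bar v$ has volume $\lesssim\mu^{-2}\log^2\lambda$. Hence $\|\bar v\|_{H^{\sigma+1}}\lesssim\gamma\lambda^{-1}\mu^\sigma\log^3\lambda$, which tends to $0$ because $\beta<\frac{2-\sigma}{2+\sigma}$.

\subsection{The trapped pulse}
We look for an approximate solution $U_a=(q_a,v_a)$ of the form
\[
v_a=\bar v+\nabla\Phi,\qquad\int_0^{q_a}c\,dq=-\bar\B\Phi-\tfrac12|\nabla\Phi|^2,\qquad\Phi=\lambda^{-2}\chi(|x|/\eps)\,\varphi(\tau,\Theta,y),
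\]
where $\bar\B=\partial_t+\bar v\cdot\nabla$ and $\varphi=\cO(1)$. Let $\mathcal R=(\mathcal R_q,\mathcal R_v)$ be the result of substituting $U_a$ into \eqref{sym}. The momentum equation gives
\[
\mathcal R_v=\curl\bar v\times\nabla\Phi+\bar v\cdot\nabla\bar v=\cO(\gamma\mu\lambda^{-2})+\bar v\cdot\nabla\bar v .
\]
The continuity equation gives
\[
c\,\mathcal R_q=(\Delta-\bar\B^2)\Phi-\tfrac12\bar\B|\nabla\Phi|^2-\nabla\Phi\cdot\nabla\bar\B\Phi-2c'(0)\,\bar\B\Phi\,\Delta\Phi+\cO(\lambda^{-2}).
\]
We compute this with the formulas
\[
\partial_1=\lambda\partial_\Theta+\gamma\partial_\tau,\qquad\nabla_{x'}=\mu\nabla_y,\qquad\bar\B=-\lambda\partial_\Theta+\tfrac\gamma2K|y|^2\partial_\Theta+\dots,
\]
where the omitted operator maps $\cO(1)$ to $\cO(\gamma^2/\lambda)$. For $t\le T$, the cutoffs contribute only $\cO(\lambda^{-m})$ for every $m$. The result is the paraxial equation
\begin{equation}\label{kz}
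\lambda c\,\mathcal R_q=2\gamma\mathcal L\varphi+\varkappa\,\partial_\Theta(\varphi_\Theta^2)+\cO(\gamma^2/\lambda),\qquad\mathcal L:=\partial_\Theta\partial_\tau+\tfrac12K|y|^2\partial_\Theta^2+\tfrac12\Delta_y .
\end{equation}

We remove the $\tau$-dependence of $\mathcal L$ by the classical lens transform. Set
\[
\varphi=R^{-1}\Psi(\phi,\vartheta,z),\qquad\vartheta=\Theta+\frac{\dot R}{2R}|y|^2,\qquad z=\frac yR .
\]
The chain rule and the definition of $K$ give
\begin{gather*}
2\gamma\mathcal L\varphi+\varkappa\,\partial_\Theta(\varphi_\Theta^2)=R^{-3}\big(2\gamma\mathcal L_0\Psi+\varkappa R\,\partial_\vartheta(\Psi_\vartheta^2)\big),\\
\mathcal L_0:=\partial_\vartheta\partial_\phi+\tfrac12|z|^2\partial_\vartheta^2+\tfrac12\Delta_z .
\end{gather*}
Consider the Laguerre functions
\[
l_0(x)=e^{-x/2},\qquad l_1(x)=(1-x)e^{-x/2},\qquad l_2(x)=(1-2x+x^2/2)e^{-x/2}.
\]
For $k>0$ they satisfy
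\begin{equation}\label{modes}
\mathcal L_0\big[e^{i(k\vartheta-j\phi)}l_n(k|z|^2)\big]=k(j-2n-1)\,e^{i(k\vartheta-j\phi)}l_n(k|z|^2).
\end{equation}
They also satisfy the identity
\begin{equation}\label{square}
l_1(x)^2=\tfrac12l_0(2x)+\tfrac12l_2(2x).
\end{equation}
The absence of $l_1(2x)$ in \eqref{square} is what prevents the pulse from resonating with itself.

Take an even $m\in C_c^\infty(-1,1)$ with integral one, and let $b=\hat m$. Define
\[
\Psi_1=A\int Nm(N(k-1))\cos(k\vartheta-3\phi)\,l_1(k|z|^2)\,dk .
\]
By \eqref{modes}, $\mathcal L_0\Psi_1=0$. Moreover,
\[
\Psi_1=A\,b(\vartheta/N)\cos(\vartheta-3\phi)\,l_1(|z|^2)+\cO(1/N).
\]
Put $R_6=1$ and $R_3=R_9=1/4$. By \eqref{square},
\[
R\,\partial_\vartheta\big((\partial_\vartheta\Psi_1)^2\big)=\tfrac12A^2b(\vartheta/N)^2\sum_{j=3,6,9}\ \sum_{n=0,2}R_j\sin(2\vartheta-j\phi)\,l_n(2|z|^2)+\cO(1/N).
\]
None of the six numbers $j-2n-1$ is zero. We can therefore set $\Psi=\Psi_1+\Psi_2$, where
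\[
\Psi_2=-\frac{\varkappa A^2b(\vartheta/N)^2}{8\gamma}\sum_{j=3,6,9}\ \sum_{n=0,2}\frac{R_j}{j-2n-1}\sin(2\vartheta-j\phi)\,l_n(2|z|^2)=\cO(1/\gamma).
\]
By \eqref{modes}, the right side of \eqref{kz} is then $\cO(1/N+1/\gamma+\gamma^2/\lambda)=\cO(1/N)$. Using \eqref{vol}, \eqref{jet} and $\beta<1/7$, we conclude for small $\delta$ that
\begin{equation}\label{res}
\|\mathcal R\|_M\lesssim\fe:=\lambda^{-2}(\gamma N)^{-1/2},\qquad|\nabla^kU_a|\lesssim\lambda^{k-1}\quad(k\ge1).
\end{equation}
Also $(q_a,\nabla\Phi)=\cO(1/\lambda)$ has $H^s$ norm $\lesssim\lambda^{s-2}(N/\gamma)^{1/2}\to0$, and $\curl v_a=\curl\bar v$. So $U_a(0)$ tends to zero in the norms of Proposition \ref{blue}.

\subsection{Stability}
Let $U=U_a+e$ be the exact solution with data $U_a(0)$. It has the stated symmetry.

\begin{lemma}\label{stab}
For large $\lambda$, the solution $U$ is smooth on $[0,T]$. As $\lambda\to\infty$,
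\[
\|e\|_{L^\infty}+\lambda\|e\|_{L^2L^\infty}+\|\nabla e\|_{L^2L^\infty}\to0 .
\]
\end{lemma}

\begin{proof}
We make the bootstrap assumption that this quantity is at most a small constant. It suffices to improve that assumption, since it also allows the solution to be continued. The error satisfies
\[
\partial_te+A_j(U)\partial_je=-(A_j(U)-A_j(U_a))\partial_jU_a-\mathcal R,\qquad e(0)=0 .
\]
The energy method, Moser's inequalities and \eqref{res} give
\[
\tfrac d{dt}\|e\|_M\lesssim(1+\lambda\|e\|_{L^\infty}+\|\nabla e\|_{L^\infty})\|e\|_M+\fe .
\]
Thus $\|e\|_M\lesssim\fe$, and $\|e\|_{L^\infty}\lesssim\lambda^{3/2}\fe\to0$.

Let $\Lambda=\lambda N^{1/10}$. If $M$ is large enough, the frequencies of $e$ above $\Lambda$ make a negligible contribution. It remains to show that $\Lambda\|P_{\le\Lambda}e\|_{L^2L^\infty}\to0$. Write $e=e_++e_-$, where $e_-$ is the divergence-free part of the velocity.

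For $e_+$, we compare with the flat acoustic system. By \eqref{jet} and the bootstrap assumption, $F:=\partial_te+A_j(0)\partial_je$ satisfies $\|F\|_{L^2L^2}\lesssim\gamma\fe\log^2\lambda$. The classical Strichartz estimate in $\R^{1+3}$ \cite[Chapter 8]{BCD} states that, for $|I|\le1$ and $\delta'>0$,
\[
\|P_{\le\Lambda}e_+\|_{L^2(I;L^\infty)}\lesssim\Lambda^{1+\delta'}\big(\|e\|_{L^\infty L^2}+\|F\|_{L^1(I;L^2)}\big).
\]
Apply it on intervals of length $1/\gamma$, and sum the squares. For small $\delta'$ we get
\[
\Lambda\|P_{\le\Lambda}e_+\|_{L^2L^\infty}\lesssim\Lambda^{2+\delta'}\gamma^{1/2}\fe\log^2\lambda=\Lambda^{\delta'}N^{-3/10}\log^2\lambda\to0 .
\]

For $e_-$, we use the vorticity equation \eqref{transport}. It gives $\|\curl v\|_{L^\infty}\lesssim\|\curl\bar v\|_{L^\infty}$, so by \eqref{jet},
\[
\|\curl e_-\|_{L^\infty}\lesssim\gamma^{3/2}\lambda^{-1/2}\log^2\lambda.
\]
At each dyadic frequency $\nu$, the function $e_-$ is bounded by $\min\{\nu^{3/2}\fe,\ \nu^{-1}\|\curl e_-\|_{L^\infty}\}$. Summing in $\nu$,
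\[
\Lambda\|e_-\|_{L^\infty}\lesssim\Lambda\,\fe^{2/5}\|\curl e_-\|_{L^\infty}^{3/5}\lesssim N^{-1/10}(\gamma^7/\lambda)^{1/10}\log^2\lambda\to0 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{blue}}\label{ss4}
By symmetry, the ray with $x(0)=0$ and $\xi(0)=(1,0,0)$ stays on the axis. Along it,
\[
\frac{d\Theta}{dt}=\lambda(v^1+c-1),\qquad\frac d{dt}\log|\xi|=-\partial_1(v^1+c).
\]
On the axis we have $v_a^1+c(q_a)-1=\lambda^{-1}\varkappa\,\varphi_\Theta+\cO(\gamma\lambda^{-2})$. By Lemma \ref{stab}, $d\Theta/dt$ is bounded in $L^2(0,T)$. So $\Theta(t)$ is bounded and equicontinuous, uniformly in $\lambda$. Up to errors that tend to zero in $L^2(0,T)$,
\[
\frac{d\Theta}{dt}=-\varkappa AR^{-1}\sin(\Theta-3\phi),\qquad\frac d{dt}\log|\xi|=\varkappa AR^{-1}\cos(\Theta-3\phi).
\]
Here $R$ and $\phi$ are evaluated at $\tau=\gamma t+o(1)$. The average in $\tau$ of the periodic function $R^{-1}e^{-3i\phi}$ is
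\[
\frac{\int_0^{2\pi}Re^{-3i\phi}\,d\phi}{\int_0^{2\pi}R^2\,d\phi}=\frac29 .
\]
Since $\gamma\to\infty$, every subsequential limit of $\Theta$ solves $d\Theta/dt=-\frac29\varkappa A\sin\Theta$ with $\Theta(0)=0$. Hence $\Theta\to0$ uniformly, and $\log|\xi(T)|\to\frac29\varkappa AT>\log L$. Taking $\lambda$ large proves the proposition. \qed

\subsection{Norm inflation}
Fix a compact neighborhood $\mathfrak K$ of the state $U=0$, away from vacuum. We use the relative entropy estimate \cite[Chapter 5]{Da} in the following form. Let $U'$ be a weak solution that satisfies the local energy identity. Let $U_h$ be a Lipschitz function that solves \eqref{sym} up to an error $\mathcal R_h$. Suppose that both take values in $\mathfrak K$ and agree on $B_{2\eps}$ at $t=0$. Then there is $C_2\ge4$, depending only on $\mathfrak K$, such that for $T=\eps/C_2$,
\begin{equation}\label{relent}
\|(U'-U_h)(T)\|_{L^2(B_\eps)}\le C_2\,e^{C_2T\|\nabla U_h\|_{L^\infty}}\|\mathcal R_h\|_{L^1L^2}.
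\end{equation}
Solutions in $L^\infty H^s$ satisfy the energy identity, since they are continuous and locally $H^1$ in spacetime.

\begin{proposition}[Norm inflation]\label{inflation}
Let $\eps$ be small and $T=\eps/C_2$. There are smooth data $U_0$, supported in $B_\eps$, with $\|U_0\|_{H^s}+\|\curl v_0\|_{H^\sigma}\lesssim\eps$ and the following property. Every solution $U'\in L^\infty([0,T];H^s)$ that takes values in $\mathfrak K$ and equals $U_0$ on $B_{2\eps}$ at $t=0$ satisfies $\|v'(T)\|_{H^s}\ge1/\eps$. The implicit constant is independent of $\eps$.
\end{proposition}

\begin{proof}
Take $U$ and the ray from Proposition \ref{blue}, with $L=\eps^{-2}$. Consider the wave operator
\[
\mathcal P\Phi=\varrho\,\B(c^{-2}\B\Phi)-\dv(\varrho\nabla\Phi).
\]
The Gaussian beam construction \cite{Ra,Sb} provides functions $\Phi_h=h^{1/4}a\,e^{i\psi/h}$, for $0<h\ll1$, with the following properties.
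\begin{itemize}
\item The smooth amplitude $a$ is supported in $B_\eps$, near the ray, and does not vanish on the ray.
\item On the ray, $\psi$ is real, $\nabla\psi=\xi(t)$ and $\B\psi=-c|\xi(t)|$. Near it, $\operatorname{Im}\psi\approx|x-x(t)|^2$.
\item $\|\mathcal P\Phi_h\|_{L^2([0,T]\times\R^3)}=O(h^{1/2})$.
\end{itemize}
We normalize $a$ so that $\|\nabla\Phi_h(0)\|_{L^2}\to1$ as $h\to0$.

The quantity $\int\varrho c^{-2}\operatorname{Im}(\bar\Phi_h\B\Phi_h)\,dx$ has time derivative $\operatorname{Im}\int\bar\Phi_h\mathcal P\Phi_h\,dx$, so it changes by $O(h^{3/2})$. It equals $-h\varrho\,(c|\xi|)^{-1}\|\nabla\Phi_h\|_{L^2}^2(1+o(1))$, with $\varrho$ and $c$ evaluated on the ray. Hence $\|\nabla\Phi_h(T)\|_{L^2}^2\approx|\xi(T)|$ for small $h$, with absolute constants.

Define
\[
U_h=U+\eps h^s\operatorname{Re}(-c^{-1}\B\Phi_h,\nabla\Phi_h),\qquad U_0=U_h(0).
\]
For small $h$, the added term has $H^s$ norm $\lesssim\eps$ at $t=0$, and its velocity is a gradient. So $U_0$ has the stated size. The gradient of the added term is $O(h^{s-7/4})$ in $L^\infty$, so $U_h$ is Lipschitz uniformly in $h$.

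The part of $\mathcal R_h$ that is linear in $\Phi_h$ is
\[
\eps h^s\operatorname{Re}\big(-c\varrho^{-1}\mathcal P\Phi_h,\ \curl v\times\nabla\Phi_h\big).
\]
By symmetry, $\curl v$ vanishes on the axis, so this part is $O(h^{s+1/2})$ in $L^1L^2$. The remaining part is $O(h^{2s-7/4})$. Thus \eqref{relent} gives $\|(U'-U_h)(T)\|_{L^2(B_\eps)}=o(h^s)$, uniformly in $U'$.

Finally, pair $v'(T)$ with $\nabla\bar\Phi_h(T)$. The Fourier transform of $\Phi_h(T)$ concentrates at $\xi(T)/h$, and $v$ is smooth. Therefore
\[
\tfrac14\eps h^s\|\nabla\Phi_h(T)\|_{L^2}^2\le\Big|\int v'\cdot\nabla\bar\Phi_h\,dx\Big|\lesssim\|v'(T)\|_{H^s}\Big(\frac h{|\xi(T)|}\Big)^s\|\nabla\Phi_h(T)\|_{L^2}.
\]
So $\|v'(T)\|_{H^s}\gtrsim\eps L^{s+1/2}\ge\eps^{-4}$ for small $h$, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{ill}}
Apply Proposition \ref{inflation} with $\eps_n=2^{-n}\eps_0$. Translate the resulting data so that the balls of radius $2\eps_n$ are disjoint and converge to a point, and add the data together. The sum is compactly supported and smooth away from that point. Its norm is $\lesssim\eps_0$, which is at most $\eps$ if $\eps_0$ is small.

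Suppose that there is a solution in $L^\infty([0,T];H^s)$ with $\inf\varrho>0$. Then $\int\varrho S^2\,dx$ is conserved, so $S\equiv0$. The solution is uniformly continuous, so after decreasing $T$ it takes values in $\mathfrak K$. It is weakly continuous in $H^s$, so its $H^s$ bound holds at every time. But Proposition \ref{inflation} gives $\|v(\eps_n/C_2)\|_{H^s}\ge1/\eps_n$ for all large $n$. This is a contradiction. \qed

\end{document}
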